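\documentclass[reqno,centertags,12pt]{amsart}
\usepackage[letterpaper,margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal polynomial meshes on arbitrary compact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 41A17; Secondary 41A05, 41A63, 42C05}
\keywords{Optimal meshes, Norming sets, Marcinkiewicz--Zygmund inequalities,
Interpolation, Widom factors, Fekete points}

\begin{abstract}
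We prove that every compact set $K\subset\C^N$ carries optimal polynomial
meshes. If $D$ is the dimension of the space of polynomials of degree at most
$n$ on $K$, then $(1+\eps)D$ points control the supremum norm, with a constant
depending only on $N$ and $\eps$. We obtain the same density in
Marcinkiewicz--Zygmund inequalities for all compactly supported measures and all
$0<p<\infty$, and bounded interpolation at $(1-\eps)D$ points. The proofs rest on
a determinant inequality, which yields a discrete multivariate analog of the
entropy lower bound for Widom factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a nonempty compact subset of $\C^N$, let $\cP_n(K)$ be the space of
restrictions to $K$ of polynomials of total degree at most $n$, and let $D_n(K)$
be its dimension. We write $\|\cdot\|_K$ for the supremum norm on $K$. A finite
set $X\subset K$ is a \emph{mesh of degree $n$ with constant $C$} if
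\begin{align}\label{Mesh}
\|P\|_K\le C\|P\|_X,\quad P\in\cP_n(K).
\end{align}
Every mesh has at least $D_n(K)$ points, and the classical Fekete points give
\eqref{Mesh} with $|X|=D_n(K)$ and $C=D_n(K)$. Applying this to $P^j$ with $j$ of
order $\log n$ gives a constant independent of $n$ and
\begin{align}\label{LogMesh}
|X|=O\big((n\log n)^N\big),
\end{align}
see Bloom, Bos, Calvi and Levenberg \cite{BBCL12}.

Meshes with bounded constants were introduced into approximation theory by Calvi
and Levenberg \cite{CL08}. Kro\'o \cite{Kro11} called them \emph{optimal} if
$|X|=O(n^N)$, studied which sets have optimal meshes, and conjectured that all
convex bodies in $\R^N$ do. Optimal meshes were constructed on polytopes and on
several classes of smooth domains \cite{Kro11,Pia16}, and on planar convex
domains \cite{Kro19}. Dai and Prymak \cite{DP24} proved the conjecture in all
dimensions. These constructions depend on the geometry of $K$. To our knowledge,
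\eqref{LogMesh} has remained the best bound for a general compact set, and it has
been open whether the logarithm can be removed.

The situation for $L^p$ norms is similar. Marcinkiewicz--Zygmund inequalities
with $O(n^N)$ points are known under regularity assumptions, for example for
doubling weights on an interval \cite{MT00} and for $C^2$ domains \cite{DP22}.
For arbitrary measures they follow from the theorem of Batson, Spielman and
Srivastava \cite{BSS12} when $p=2$ and, by taking powers, when $p$ is an even
integer \cite{Sch11}. For other $p$ the general results on $D$-dimensional
subspaces of $L^p$ surveyed in \cite{KKLT22} lose logarithmic factors if $p<2$
and need at least $D^{p/2}$ points if $p>2$.

We show that no assumption on the set or on the measure is needed, and that the
number of points can be brought arbitrarily close to the dimension. For every
compact $K\subset\C^N$, $n\in\N$ and $0<\eps\le1$ we find $X\subset K$ with
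\begin{align}\label{Main}
|X|\le(1+\eps)D_n(K),\qquad
\|P\|_K\le\Big(\frac{6N}{\eps}\Big)^N\|P\|_X,\quad P\in\cP_n(K).
\end{align}
For every finite positive measure $\mu$ with support $K$ and every $0<p<\infty$
we find at most $\lceil(1+\eps)D_n(K)\rceil$ points $x_j\in K$ and weights
$\omega_j>0$ with
\begin{align}\label{MZ}
\|P\|_{L^p(\mu)}\le\Big(\sum_j\omega_j|P(x_j)|^p\Big)^{1/p}
\le C\|P\|_{L^p(\mu)},\quad P\in\cP_n(K),
\end{align}
where $C$ depends only on $N$, $\eps$ and $\min\{p,1\}$. In the opposite
direction, for $0<\eps<1$ we find $Y\subset K$ and $f_y\in\cP_n(K)$, $y\in Y$,
with
\begin{align}\label{Int}
|Y|\ge(1-\eps)D_n(K),\qquad f_y(y')=\delta_{yy'},\qquad
\sum_{y\in Y}|f_y|\le\Big(\frac{5N+5}{\eps}\Big)^{N+3}\ \text{on }K.
\end{align}

The factors $1\pm\eps$ in \eqref{Main} and \eqref{Int} cannot be replaced by $1$,
since by Faber's theorem \cite{Fab14} the Lebesgue constants on an interval are
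unbounded for every choice of nodes. That a small excess of degree removes this
obstruction on an interval goes back to Bernstein, see \cite{EKS89}. Sampling and
interpolation near the critical density were obtained on spheres by Marzo and
Ortega-Cerd\`a \cite{MO10}, and for positive line bundles on compact complex
manifolds by Lev and Ortega-Cerd\`a \cite{LO16}.

Our Theorem \ref{LBthm} resembles the lower bound for Widom factors of Alpan \cite{Alp19} and
Alpan and Zinchenko \cite{AZ20}. Let $K\subset\C$ be non-polar, with capacity
$C(K)$ and equilibrium measure $\mu_K$, and let $d\mu=f\,d\mu_K$. Then every
monic polynomial $P$ of degree $n$ satisfies
\begin{align}\label{AZ}
\int|P|^2d\mu\ge S(\mu)\,C(K)^{2n},\qquad S(\mu)=\exp\int\log f\,d\mu_K .
\end{align}
The proof combines Jensen's inequality with Frostman's theorem, and
\cite[Section 2]{AZ20} goes on to minimize the ratio of the two sides over $\mu$.
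Both steps have analogs here for discrete measures in several variables. The counting
measure of a finite set $X$ replaces $\mu_K$, and its Vandermonde determinant
replaces the capacity. The lower bound guarantees that a suitable ratio has a
minimizer, and the support of the minimizer turns out to be the mesh in
\eqref{Main}. Widom factors in $\C^N$ are studied from a different point of view
in \cite{ABL25}.

The device of multiplying a polynomial by the square of a reproducing kernel and
interpolating at Fekete points is taken from \cite{MO10,LO16}. Reproducing
kernels are also used to construct meshes by Bos and Vianello \cite{BV19}. These
arguments need estimates for the kernel, which are not available on a general
set. Here the kernel is one of the unknowns of the extremal problem, and the
estimates are the conditions for an extremum.

The sections are arranged as follows. Section 2 contains the analog of
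\eqref{AZ}. In Section 3 we prove \eqref{Main} and find the sharp order of the
number of points needed on real sets when the constant is close to $1$. Section 4
is devoted to \eqref{MZ} and Section 5 to \eqref{Int}. Section 6 lists some
questions that remain.

\section{An entropy lower bound for discrete measures}

In this section we prove the inequalities on which the rest of the paper
depends. It is convenient to use homogeneous polynomials. Fix a nonempty compact
set $E\subset\C^{N+1}\setminus\{0\}$. Let $\cQ_k$ be the space of restrictions to
$E$ of homogeneous polynomials of degree $k$, and put
\begin{align*}
h_k=\dim\cQ_k,\qquad d_k=\binom{k+N}{N}.
\end{align*}
For $E=\{1\}\times K$ we have $\cQ_k=\cP_k(K)$ and $h_k=D_k(K)$.

Order the multi-indices lexicographically. A homogeneous polynomial is
\emph{monic with exponent $\gamma$} if it is $z^\gamma$ plus a combination of
earlier monomials of the same degree. Products of monic polynomials are monic,
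and their exponents add. Call $\gamma$ \emph{standard} if no monic polynomial
with exponent $\gamma$ vanishes identically on $E$, and let $\Gamma_k$ be the set
of standard multi-indices of length $k$. If $\gamma$ is standard and
$\alpha\le\gamma$ componentwise, then $\alpha$ is standard. On $E$ every monomial
is a combination of standard monomials that are not later than it, and
$\{z^\gamma\}_{\gamma\in\Gamma_k}$ is a basis of $\cQ_k$.

For $X=(x_1,\dots,x_{h_k})\in E^{h_k}$ put
\begin{align*}
\Delta(X)=\det\big(x_j^\gamma\big)_{\gamma\in\Gamma_k,\,1\le j\le h_k}.
\end{align*}
This determinant is not identically zero, and it does not change if each
$z^\gamma$ is replaced by a monic polynomial with exponent $\gamma$. If
$\Delta(X)\ne0$, let $\ell_j\in\cQ_k$ be the Lagrange polynomials,
$\ell_j(x_i)=\delta_{ij}$. Replacing $x_j$ by $x$ multiplies $\Delta(X)$ by
$\ell_j(x)$.

Let $H$ be an inner product on $\cQ_m$. We write $H(P)$ for the squared norm of
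$P$ and $\det H$ for the Gram determinant of the standard monomials. The inner
product in which these monomials are orthonormal is denoted by $H_0$. Let
$q_\alpha$, $\alpha\in\Gamma_m$, be the monic orthogonal polynomials for $H$ and
$\tau_\alpha$ their norms. Then
\begin{align}\label{Det}
\det H=\prod_{\alpha\in\Gamma_m}\tau_\alpha^2,\qquad
\text{and}\quad\tau_\alpha\ge1\ \text{ if }H\ge H_0 .
\end{align}
Each set $\{H\ge H_0:\det H\le c\}$ is compact. Let $R^H_x\in\cQ_m$ be the
reproducing kernel at $x\in E$, so that $\ip{P}{R_x^H}=P(x)$, and let
\begin{align}\label{Berg}
B_H(x)=R^H_x(x)=H(R^H_x)=\sum_{\alpha\in\Gamma_m}
\frac{|q_\alpha(x)|^2}{\tau_\alpha^2}=\max_{P\ne0}\frac{|P(x)|^2}{H(P)}.
\end{align}
The function $B_H$ is continuous, and it is positive because $0\notin E$. Adding
$w|P(x)|^2$ to $H(P)$ multiplies $\det H$ by $1+wB_H(x)$.

We compare different degrees by means of P\'olya's urn. Choose
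$(\pi_0,\dots,\pi_N)$ uniformly in the probability simplex. Given this vector,
let $\xi_1,\xi_2,\dots$ be independent and equal to $i$ with probability $\pi_i$.
For a finite set $I\subset\N$ let $\gamma(I)$ be the multi-index whose $i$-th
entry is the number of $t\in I$ with $\xi_t=i$. If $|I|=|\alpha|=j$, then by
Dirichlet's integral
\begin{align}\label{Urn}
\mathbb P\big(\gamma(I)=\alpha\big)=\frac{j!}{\alpha!}\cdot
\frac{N!\,\alpha!}{(j+N)!}=\frac1{d_j}.
\end{align}
In particular, $\gamma(I)$ is standard with probability $h_j/d_j$. Since
$\gamma(I)\le\gamma(I')$ for $I\subset I'$, we recover the known fact that
$h_j/d_j$ is nonincreasing. Together with
$d_k/d_m=\prod_{i=1}^N\frac{k+i}{m+i}$ this gives
\begin{align}\label{Dim}
\frac{h_k}{h_n}\le\Big(\frac kn\Big)^N,\quad 1\le n\le k,\qquad\qquad
\frac{d_k}{d_m}\le\Big(\frac{k+1}{m+1}\Big)^N,\quad 0\le m\le k.
\end{align}

The next lemma plays the part of Frostman's theorem. Its proof is modeled on
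Zakharyuta's comparison of Vandermonde determinants with Chebyshev constants
\cite{Zak75}.

\begin{lemma}\label{FrostLem}
Let $s\in\N$, $k\ge2sm$ and $\lambda=d_k/d_m$. There is a constant
$C_0=C_0(E,k,m,s)$ such that for all inner products $H\ge H_0$ on $\cQ_m$ and all
$X\in E^{h_k}$,
\begin{align}\label{Frost}
|\Delta(X)|\le C_0(\det H)^{s\lambda}\prod_{j=1}^{h_k}B_H(x_j)^s .
\end{align}
\end{lemma}
\begin{proof}
Let $I=\{1,\dots,k\}$, let $I_1,\dots,I_{2s}$ be disjoint $m$-element subsets of
$I$, and put $\alpha_i=\gamma(I_i)$. Then $\sum_i\alpha_i\le\gamma(I)$, so all
$\alpha_i$ are standard when $\gamma(I)$ is. For $\gamma\in\Gamma_k$ let
$t(\gamma)$ be the smallest value of $\sum_i\log\tau_{\alpha_i}$ on the event
$\gamma(I)=\gamma$. By \eqref{Urn} and \eqref{Det},
\begin{align}\label{Avg}
\sum_{\gamma\in\Gamma_k}t(\gamma)
\le d_k\,\mathbb E\Big[\mathbf 1_{\{\gamma(I)\in\Gamma_k\}}
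\sum_{i=1}^{2s}\log\tau_{\alpha_i}\Big]
\le\frac{2s\,d_k}{d_m}\sum_{\alpha\in\Gamma_m}\log\tau_\alpha
=s\lambda\log\det H .
\end{align}
The second inequality uses $\log\tau_\alpha\ge0$.

For each $\gamma\in\Gamma_k$ take $\alpha_1,\dots,\alpha_{2s}$ at which
$t(\gamma)$ is attained, and set
\begin{align*}
P_\gamma=z^{\gamma-\sum_i\alpha_i}\prod_{i=1}^{2s}q_{\alpha_i}.
\end{align*}
This polynomial is monic with exponent $\gamma$. If $b$ bounds the coordinate
functions on $E$, then \eqref{Berg} gives
$|P_\gamma(x)|\le b^{k-2sm}e^{t(\gamma)}B_H(x)^s$ on $E$. Expanding
$\Delta(X)=\det(P_\gamma(x_j))$ and using \eqref{Avg}, we obtain \eqref{Frost}
with $C_0=h_k!\,b^{(k-2sm)h_k}$.
\end{proof}

Suppose that $\Delta(X)\ne0$ and let $\nu_X$ be the normalized counting measure
of $X$. For $d\mu=f\,d\nu_X$ with $f>0$ define
\begin{align*}
S(\mu)=\exp\int\log f\,d\nu_X,\qquad
H_\mu(P)=H_0(P)+\int|P|^2d\mu,\quad P\in\cQ_m.
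\end{align*}
By \eqref{Det}, the following is a lower bound for the product of the norms of
the monic orthogonal polynomials of $H_\mu$.

\begin{theorem}\label{LBthm}
Let $k\ge2m$ and $\lambda=d_k/d_m$. There is $c_0=c_0(E,k,m)>0$ such that for all
$X\in E^{h_k}$ and $\mu$ as above,
\begin{align}\label{LB}
(\det H_\mu)^\lambda\ge c_0\,S(\mu)^{h_k}\,|\Delta(X)|.
\end{align}
\end{theorem}
\begin{proof}
Write $B=B_{H_\mu}$. Since $\int|q_\alpha|^2d\mu\le\tau_\alpha^2$, we have
$\int B\,d\mu\le h_m$. Jensen's inequality and Lemma \ref{FrostLem} with $s=1$
give
\begin{align*}
h_m\ge\int Bf\,d\nu_X\ge S(\mu)\exp\int\log B\,d\nu_X
\ge S(\mu)\bigg(\frac{|\Delta(X)|}{C_0(\det H_\mu)^\lambda}\bigg)^{1/h_k}.
\end{align*}
This is \eqref{LB} with $c_0=C_0^{-1}h_m^{-h_k}$.
\end{proof}

The constants $C_0$ and $c_0$ serve only to show that certain extrema are
attained. Only the exponent $\lambda$, which does not depend on $E$, enters the
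final estimates.

\section{Optimal meshes for the supremum norm}

We now minimize the ratio of the two sides of \eqref{LB}, with a slightly larger
exponent, over both the points and the weights.

\begin{theorem}\label{MeshThm}
Let $n,m\ge0$, $k=n+2m$ and $\Lambda>d_k/d_m$. There is a set $X\subset E$ of
$h_k$ points such that
\begin{align}\label{MeshH}
\|P\|_E\le\Lambda\|P\|_X,\quad P\in\cQ_n .
\end{align}
\end{theorem}
\begin{proof}
For $X\in E^{h_k}$ and $w\in[0,\infty)^{h_k}$ let
\begin{align*}
H(P)=H_0(P)+\sum_jw_j|P(x_j)|^2,\quad P\in\cQ_m,\qquad
F(X,w)=\frac{|\Delta(X)|\prod_jw_j}{(\det H)^\Lambda}.
\end{align*}
The function $F$ is continuous and not identically zero. By Theorem \ref{LBthm},
$F$ is at most a constant times $(\det H)^{\lambda-\Lambda}$, where
$\lambda=d_k/d_m$. Since $\det H\ge1+w_j\min_EB_{H_0}$ for each $j$, it follows
that $F\to0$ uniformly in $X$ as $\max_jw_j\to\infty$. Hence $F$ attains a
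positive maximum. Fix a maximizer $(X,w)$ and write $B=B_H$.

We claim that the Lagrange polynomials of $X$ satisfy
\begin{align}\label{EL}
|\ell_j(x)|\le\Lambda w_jB(x),\quad x\in E,\ 1\le j\le h_k.
\end{align}
Let $H_j$ be $H$ with the $j$-th term of the sum removed, and write
$B_j=B_{H_j}$. If $(x_j,w_j)$ is replaced by $(x,t)$, then $F$ becomes
\begin{align*}
\frac{|\ell_j(x)|\,t}{(1+tB_j(x))^\Lambda}
\end{align*}
times a positive factor that does not depend on $x$ and $t$. As $\Lambda>1$, the
function $t/(1+tb)^\Lambda$ has its only maximum at $tb=1/(\Lambda-1)$, and the
maximal value is proportional to $1/b$. Maximality of $(X,w)$ therefore gives
\begin{align}\label{EL2}
w_jB_j(x_j)=\frac1{\Lambda-1},\qquad
|\ell_j(x)|\le\frac{B_j(x)}{B_j(x_j)}=(\Lambda-1)w_jB_j(x).
\end{align}
By \eqref{Berg} and the first relation in \eqref{EL2},
\begin{align*}
H\le\big(1+w_jB_j(x_j)\big)H_j=\frac{\Lambda}{\Lambda-1}H_j .
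\end{align*}
Thus $(\Lambda-1)B_j\le\Lambda B$, and \eqref{EL} follows.

Let $P\in\cQ_n$ and $x\in E$. The polynomial $P\cdot(R^H_x)^2$ belongs to
$\cQ_k$, so it coincides with its Lagrange interpolant at $X$. Evaluating at $x$
and using \eqref{EL} and \eqref{Berg}, we get
\begin{align*}
|P(x)|B(x)^2&\le\sum_j|P(x_j)|\,|R^H_x(x_j)|^2\,|\ell_j(x)|
\le\Lambda B(x)\|P\|_X\sum_jw_j|R^H_x(x_j)|^2\\
&\le\Lambda B(x)\|P\|_X\,H(R^H_x)=\Lambda B(x)^2\|P\|_X .
\end{align*}
Division by $B(x)^2$ proves \eqref{MeshH}.
\end{proof}

\begin{corollary}\label{MeshCor}
For every nonempty compact $K\subset\C^N$, $n\in\N$ and $0<\eps\le1$ there is a
set $X\subset K$ satisfying \eqref{Main}. In particular, $K$ has optimal meshes.
\end{corollary}
\begin{proof}
Take $E=\{1\}\times K$, $\eta=\eps/(2N)$, $m=\lfloor\eta n/2\rfloor$ and
$k=n+2m$. By \eqref{Dim},
$h_k\le(1+\eta)^Nh_n\le e^{\eps/2}h_n\le(1+\eps)h_n$. Also,
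\begin{align*}
\frac{k+1}{m+1}<\frac2\eta+2\le\frac{6N}\eps ,
\end{align*}
so Theorem \ref{MeshThm} applies with $\Lambda=(6N/\eps)^N$.
\end{proof}

The same conclusion holds for the weighted norm $\|wP\|_K$, with the same
constant, for every positive continuous weight $w$. To see this, take
$E=\{w(x)^{1/n}(1,x):x\in K\}$, which does not change the numbers $h_k$.

Our next result concerns constants close to $1$. For an interval the upper bound
is due to Ehlich and Zeller \cite{EZ64}.

\begin{theorem}
Let $K\subset\R^N$ be nonempty and compact, $n\in\N$ and $0<\delta\le1$. Then $K$
has a mesh $X$ of degree $n$ with constant $1+\delta$ such that
\begin{align}\label{Delta}
|X|\le\Big(\frac{28\,n}{\sqrt\delta}\Big)^N .
\end{align}
The order in $n$ and $\delta$ is sharp: if $K=[-1,1]^N$, $n\ge2$ and
$\delta<1/(11N)$, then every such mesh has at least $(n/(7\sqrt{N\delta}))^N$
points.
\end{theorem}
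\begin{proof}
Let $j=\lceil2N/\sqrt\delta\rceil$, so that $j\le3N/\sqrt\delta$. Theorem
\ref{MeshThm}, with both $n$ and $m$ replaced by $jn$, gives a mesh $X$ of degree
$jn$ with constant $3^N$. Since
$|X|\le d_{3jn}\le(e(3jn+N)/N)^N$, it satisfies \eqref{Delta}.

Let $P\in\cP_n(K)$ with $\|P\|_X\le1$, and let $\theta\in\R$. On $\R^N$ the
function $Q=\operatorname{Re}(e^{i\theta}P)$ is a real polynomial of degree at
most $n$. If $T_j$ is the Chebyshev polynomial, then $\|T_j(Q)\|_X\le1$, and
hence $\|T_j(Q)\|_K\le3^N$. As $T_j(\cosh t)\ge e^{jt}/2$ and
$\log(2\cdot3^N)\le2N$, we find
\begin{align*}
\|Q\|_K\le\cosh(2N/j)\le\cosh\sqrt\delta\le1+\delta.
\end{align*}
Since $\theta$ is arbitrary, $\|P\|_K\le1+\delta$.

For the lower bound let $l$ be the odd number in $\{n,n+1\}$, and define a
polynomial $g$ of degree $l-1$ by
\begin{align*}
g(\sin\phi)=\frac{\sin l\phi}{l\sin\phi}
=\frac1l\sum_{|i|\le(l-1)/2}\cos2i\phi,\quad|\phi|\le\frac\pi2 .
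\end{align*}
If $l|\phi|\ge2$, then $|g(\sin\phi)|\le\pi/4$. If $l|\phi|\le2$, then
$0\le g(\sin\phi)\le1-(l^2-1)\phi^2/9$, because $\cos t\le1-t^2/3$ for
$|t|\le2$. As $l\ge3$, it follows that
\begin{align*}
|g(t)|\le1-\tfrac1{11}\min\{n^2t^2,1\},\quad -1\le t\le1.
\end{align*}
For $y\in[-1,1]^N$ the polynomial $P(x)=N^{-1}\sum_ig((x_i-y_i)/2)$ equals $1$ at
$y$. Hence a mesh with constant $1+\delta$ contains a point $x$ with
$|P(x)|\ge1-\delta$. This forces $|x_i-y_i|\le7\sqrt{N\delta}/n$ for all $i$. So
the cubes of side $14\sqrt{N\delta}/n$ centered at the points of the mesh cover
$[-1,1]^N$, and a comparison of volumes finishes the proof.
\end{proof}

\section{Marcinkiewicz--Zygmund inequalities for arbitrary measures}

Here and in Section 5 we work with two inner products, $G$ on $\cQ_k$ and $H$ on
$\cQ_m$. Let
\begin{align*}
u(x)=\frac{R^G_x}{B_G(x)^{1/2}},\qquad v(x)=\frac{R^H_x}{B_H(x)^{1/2}},\qquad
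\kappa(x,y)=|\ip{v(x)}{v(y)}|^2 .
\end{align*}
The vectors $u(x)$ and $v(x)$ have norm one, and we denote by $U_x$ and $V_x$ the
orthogonal projections onto them. If $A$ is self-adjoint with respect to $G$ and
$G_t(P)=\ip{(I+tA)P}{P}$, then as $t\to0$,
\begin{align}\label{Var}
\begin{split}
\log\det G_t&=\log\det G+t\tr A+O(t^2),\\
\log B_{G_t}(x)&=\log B_G(x)-t\tr(AU_x)+O(t^2),
\end{split}
\end{align}
uniformly on $E$. We call this the variation of $G$ in the direction $A$. The
same formulas hold for $H$, with $V_x$ in place of $U_x$.

We look for positive measures $\rho$ on $E$ such that
\begin{align}\label{Frame}
\int U_x\,d\rho(x)=I,\qquad\int V_x\,d\rho(x)\le\Lambda I .
\end{align}
Taking the trace shows that $\rho(E)=h_k$. The first condition can be arranged
for any subspace of $L^p$, $p\ge1$, by the change of density of Lewis
\cite{Lew78}. Lemma \ref{FrostLem} allows us to arrange both at once.

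\begin{lemma}\label{LewisLem}
Let $\mu$ be a finite positive measure with support $E$. Let $0<p<\infty$,
$s\in\N$, $k\ge2sm$ and $\Lambda>d_k/d_m$. There are $G$ and $H$ such that a
constant multiple $\rho$ of the measure $(B_G^{1/2}B_H^{-s})^p\,d\mu$ satisfies
\eqref{Frame}.
\end{lemma}
\begin{proof}
Put $a=h_k$, $\lambda=d_k/d_m$ and
\begin{align*}
J(G,H)=\log\det G+\frac{2a}p\log\int\big(B_G^{1/2}B_H^{-s}\big)^pd\mu
-2s\Lambda\log\det H .
\end{align*}
Let $\rho_{G,H}$ be the multiple of $(B_G^{1/2}B_H^{-s})^p\,d\mu$ with mass $a$.
Neither $J$ nor $\rho_{G,H}$ changes when $G$ is multiplied by a constant.

First, fix $H$ and minimize $J$ over $G$ with $\det G=1$. Let $\eta$ be the
smallest eigenvalue of the Gram matrix of $G$. Then $B_G\ge|P|^2/\eta$ for some
$P\in\cQ_k$ whose coefficient vector has length one. Since $\mu$ has support $E$,
the integral $\int|P|^pd\mu$ is bounded away from zero for such $P$. So
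$J\to\infty$ as $\eta\to0$, locally uniformly in $H$. Hence the minimum $j(H)$ is
attained, and the minimizers stay in a compact set when $H$ does. By \eqref{Var},
every minimizer $G$ satisfies $\int U_x\,d\rho_{G,H}=I$.

All minimizers give the same measure $\rho_{G,H}$. Indeed, let $G'$ and $G''$ be
two of them. Take a basis that is orthonormal for $G'$ and orthogonal for $G''$,
with squared norms $\eta_i$. Let $G$ make this basis orthogonal with squared
norms $\eta_i^{1/2}$. Then $\det G=1$ and $B_G\le(B_{G'}B_{G''})^{1/2}$. The
Cauchy--Schwarz inequality for the integral gives $J(G,H)\le j(H)$, and the
inequality is strict unless $B_{G'}/B_{G''}$ is constant $\mu$-a.e.

Next, we maximize $j(H)$ over $H\ge H_0$. Given $H$, let $X\in E^a$ maximize
$|\Delta(X)|\prod_iB_H(x_i)^{-s}$, so that
$|\ell_i(x)|\le B_H(x)^s/B_H(x_i)^s$ on $E$. For
$G(P)=\sum_i|P(x_i)|^2B_H(x_i)^{-2s}$ we then have $B_G\le aB_H^{2s}$. By Lemma
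\ref{FrostLem},
\begin{align*}
\det G=|\Delta(X)|^2\prod_iB_H(x_i)^{-2s}\le C_0^2(\det H)^{2s\lambda}.
\end{align*}
Thus $j(H)\le\mathrm{const}-2s(\Lambda-\lambda)\log\det H$. As an infimum of
continuous functions, $j$ is upper semicontinuous. It therefore attains its
maximum at some $H\ge H_0$. Let $G$ be a minimizer for this $H$ and put
$\rho=\rho_{G,H}$.

Finally, let $H_t$, $t>0$, be the variation of $H$ in a direction $A\ge0$, and
let $G^t$ be a minimizer for $H_t$. Since $H_t\ge H_0$, \eqref{Var} gives
\begin{align*}
0\ge j(H_t)-j(H)&\ge J(G^t,H_t)-J(G^t,H)\\
&=2st\Big(\int\tr(AV_x)\,d\rho_{G^t,H}(x)-\Lambda\tr A\Big)+O(t^2).
\end{align*}
Every limit point of $G^t$ as $t\to0$ is a minimizer for $H$, so it gives the
measure $\rho$. Hence $\int\tr(AV_x)\,d\rho\le\Lambda\tr A$ for all $A\ge0$,
which is the second condition in \eqref{Frame}.
\end{proof}

The next lemma is a form of the sparsification theorem of \cite{BSS12}, in the
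version with two families of vectors due to Boutsidis, Drineas and Magdon-Ismail
\cite{BDM14}. We include a short proof that covers our complex setting.

\begin{lemma}\label{BSSLem}
Suppose that $\rho$ satisfies \eqref{Frame} with $\Lambda\ge1$, and let $r$ be an
integer with $r>a=h_k$. There is a positive measure $\rho'$ supported on at most
$r$ points of $E$ such that
\begin{align}\label{Sparse}
\int U_x\,d\rho'(x)\ge\frac{(r-a)^2}{32\Lambda r^2}\,I,\qquad
\int V_x\,d\rho'(x)\le I .
\end{align}
\end{lemma}
\begin{proof}
Let $M=(r-a)/2$. For $x_1,\dots,x_r\in E$ and $w_1,\dots,w_r\ge0$ put
$T=\sum_jw_jU_{x_j}$ and $S=\sum_jw_jV_{x_j}$. Maximize
\begin{align*}
c^M\det(T-cI)\det(I-S)
\end{align*}
over the points, the weights and $c\ge0$, subject to $T\ge cI$ and $S\le I$. The
admissible set is compact because $\sum_jw_j=\tr S\le h_m$. The maximum is
positive because the vectors $u(x)$ span $\cQ_k$. At a maximizer define
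\begin{align*}
\phi(x)=\ip{(T-cI)^{-1}u(x)}{u(x)},\qquad\psi(x)=\ip{(I-S)^{-1}v(x)}{v(x)}.
\end{align*}
Varying $c$ gives $M/c=\tr(T-cI)^{-1}=\int\phi\,d\rho$. Multiplying all weights
by a common factor gives
\begin{align*}
\tr\big(S(I-S)^{-1}\big)=\tr\big(T(T-cI)^{-1}\big)=\sum_jw_j\phi(x_j)=a+M .
\end{align*}
Since $(I-S)^{-1}=I+S(I-S)^{-1}$, it follows from \eqref{Frame} that
\begin{align*}
\int\psi\,d\rho\le a+\Lambda(a+M)\le2\Lambda r.
\end{align*}

Choose $j$ with $w_j\phi(x_j)\le(a+M)/r=1-M/r$. Deleting the $j$-th term keeps
$T-cI$ positive definite and multiplies the objective by at least $M/r$. It does
not decrease $\phi$ and does not increase $\psi$. Inserting afterwards a point
$x$ with weight $1/(2\psi(x))$ is therefore admissible and multiplies the
objective by at least $\phi(x)/(4\psi(x))$. By maximality, $\phi\le(4r/M)\psi$ on
$E$. Integration gives $M/c\le8\Lambda r^2/M$, so
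$\rho'=\sum_jw_j\delta_{x_j}$ satisfies \eqref{Sparse}.
\end{proof}

\begin{theorem}
Let $\mu$ be a nonzero finite positive measure with compact support
$K\subset\C^N$, and let $0<p<\infty$, $n\in\N$ and $0<\eps\le1$. There are at
most $\lceil(1+\eps)D_n(K)\rceil$ points $x_j\in K$ and weights $\omega_j>0$ such
that \eqref{MZ} holds with a constant $C$ depending only on $N$, $\eps$ and
$\min\{p,1\}$.
\end{theorem}
\begin{proof}
Take $E=\{1\}\times K$ and
\begin{gather*}
q=\min\{p,1\},\qquad s=\lceil1/q\rceil,\qquad\eta=\frac\eps{2N+2},\\
m=\Big\lfloor\frac{\eta n}{2s}\Big\rfloor,\qquad k=n+2sm,\qquad
\Lambda=\Big(\frac{4s}\eta\Big)^N,\qquad r=\lceil(1+\eta)h_k\rceil .
\end{gather*}
By \eqref{Dim}, $\Lambda>d_k/d_m$ and $r\le\lceil(1+\eps)h_n\rceil$. Let $G$, $H$
and $\rho$ be given by Lemma \ref{LewisLem}, and $\rho'$ by Lemma \ref{BSSLem}.
Then $\int U_x\,d\rho'\ge cI$ with $c=\eta^2/(128\Lambda)$, and for all $x\in E$,
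\begin{align}\label{Schur}
\int\kappa(x,y)\,d\rho(y)\le\Lambda,\qquad\int\kappa(x,y)\,d\rho'(y)\le1 .
\end{align}

Let $\sigma$ be a positive measure with $\int U_y\,d\sigma\ge c_\sigma I$, where
$c_\sigma>0$. For $Q\in\cQ_k$, with the norm given by $G$,
\begin{align*}
c_\sigma\|Q\|^2\le\int|\ip Q{u(y)}|^2d\sigma(y)
\le\|Q\|^{2-q}\int|\ip Q{u(y)}|^qd\sigma(y),
\end{align*}
and therefore
\begin{align}\label{Nik}
|\ip Q{u(x)}|^q\le c_\sigma^{-1}\int|\ip Q{u(y)}|^qd\sigma(y),\quad x\in E.
\end{align}
Fix $P\in\cQ_n$ and put $F=|P|B_H^sB_G^{-1/2}$. For $Q=P\cdot(R^H_x)^{2s}$ we
have $|\ip Q{u(y)}|=B_H(x)^sF(y)\kappa(x,y)^s$. Since $\kappa\le1$,
$\kappa(x,x)=1$ and $sq\ge1$, \eqref{Nik} yields
\begin{align}\label{Sub}
F(x)^q\le c_\sigma^{-1}\int F(y)^q\kappa(x,y)\,d\sigma(y),\quad x\in E.
\end{align}

Let $t=p/q\ge1$. Take $\sigma=\rho'$ in \eqref{Sub}, raise to the power $t$, apply
H\"older's inequality and \eqref{Schur}, and integrate in $x$ against $\rho$.
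Then do the same with $\rho$ and $\rho'$ interchanged. We obtain
\begin{align*}
\int F^pd\rho\le\Lambda c^{-t}\int F^pd\rho',\qquad
\int F^pd\rho'\le\Lambda^{t-1}\int F^pd\rho .
\end{align*}
By the form of $\rho$, the integral $\int F^pd\rho$ is a fixed multiple of
$\int|P|^pd\mu$. The integral $\int F^pd\rho'$ is a sum of the values
$|P(x_j)|^p$ over the support of $\rho'$, with positive weights independent of
$P$. After rescaling these weights we get \eqref{MZ} with $C=(\Lambda/c)^{1/q}$.
\end{proof}

\section{Bounded interpolation on arbitrary compact sets}

For interpolation we use Lemma \ref{FrostLem} with $X$ fixed, as a lower bound
for $B_H$. The first step is a variant of the optimal design theorem of Kiefer
and Wolfowitz \cite{KW60} for two inner products.

\begin{lemma}\label{JohnLem}
Let $k\ge2m$ and $\Lambda>d_k/d_m$. There are $G$, $H$ and a finitely supported
positive measure $\rho$ on $E$ satisfying \eqref{Frame} such that
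\begin{align}\label{Contact}
B_GB_H^2\le1\ \text{ on }E,\qquad B_GB_H^2=1\ \text{ on the support of }\rho.
\end{align}
\end{lemma}
\begin{proof}
We minimize $J=\log\det G+2\Lambda\log\det H$ over all pairs with $H\ge H_0$ and
$B_GB_H^2\le1$ on $E$. Fix $X\in E^{h_k}$ with $\Delta(X)\ne0$, and let
$\lambda=d_k/d_m$. Hadamard's inequality and Lemma \ref{FrostLem} with $s=1$ give
\begin{align*}
\det G\ge\frac{|\Delta(X)|^2}{\prod_jB_G(x_j)}
\ge|\Delta(X)|^2\prod_jB_H(x_j)^2
\ge\frac{|\Delta(X)|^4}{C_0^2(\det H)^{2\lambda}} .
\end{align*}
Hence $J\ge\mathrm{const}+2(\Lambda-\lambda)\log\det H$, and $H$ stays in a
compact set along a minimizing sequence. Along such a sequence $B_G$ is then
bounded, so $G(P)\ge c\|P\|_E^2$ with a fixed $c>0$. As $\det G\le e^J$ is
bounded too, a minimizer $(G,H)$ exists. The compact set $Z=\{B_GB_H^2=1\}$ is
not empty, since otherwise $G$ could be scaled down.

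Consider the convex cone of pairs of self-adjoint operators generated by
$(U_x,V_x)$, $x\in Z$, and by $(0,Q)$ with $Q\ge0$, $\tr Q=1$. The generators
form a compact set on which the sum of the two traces is at least $1$, so the
cone is closed. It suffices to show that it contains $(I,\Lambda I)$. If not,
separation gives self-adjoint $A$ and $A'$ with
\begin{align*}
A'\ge0,\qquad\tr(AU_x)+\tr(A'V_x)\ge0\ \text{ on }Z,\qquad
\tr A+\Lambda\tr A'<0 .
\end{align*}
Adding a small positive multiple of $I$ to $A$, we may assume that the middle
inequality is strict. Vary $G$ in the direction $A$ and $H$ in the direction
$A'/2$, with $t>0$ small. Then $H_t\ge H_0$. By \eqref{Var}, $B_GB_H^2$ decreases
on a fixed neighborhood of $Z$, and it stays below $1$ elsewhere by compactness.
So the new pair is admissible. But $J$ changes by
$t(\tr A+\Lambda\tr A')+O(t^2)<0$, a contradiction.
\end{proof}

We select the nodes from the support of $\rho$. The selection is in the spirit of
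the restricted invertibility theorem \cite{BT87,SS12}.

\begin{theorem}\label{IntThm}
Let $k\ge2m$, $\Lambda>d_k/d_m$ and $0<\eta<1$. There are a set $Y\subset E$ with
$|Y|\ge(1-\eta)h_k$ and $f_y\in\cQ_{k+2m}$, $y\in Y$, such that
$f_y(y')=\delta_{yy'}$ for $y,y'\in Y$ and
\begin{align}\label{IntH}
\sum_{y\in Y}|f_y(x)|\le(2/\eta)^{5/2}\Lambda,\quad x\in E.
\end{align}
\end{theorem}
\begin{proof}
Take $G$, $H$ and $\rho$ from Lemma \ref{JohnLem}, and put $a=h_k$,
$\theta=2/\eta$ and $L=\Lambda\theta^2$. Among the subsets $Y$ of the support of
$\rho$ for which $S=\sum_{y\in Y}V_y<LI$, choose one that maximizes
\begin{align*}
\Psi(Y)=\theta^{|Y|}\det\big(\ip{u(y)}{u(y')}\big)_{y,y'\in Y}\,\det(I-S/L).
\end{align*}
Then $\Psi(Y)\ge\Psi(\emptyset)=1$, so the vectors $u(y)$, $y\in Y$, are linearly
independent. Let $\psi(x)=\ip{(LI-S)^{-1}v(x)}{v(x)}$. For $y\in Y$ let
$\delta_y$ be the distance from $u(y)$ to the span of the other $u(y')$,
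$y'\in Y$. Since
\begin{align*}
1\le\frac{\Psi(Y)}{\Psi(Y\setminus\{y\})}=\frac{\theta\delta_y^2}{1+\psi(y)}
\end{align*}
and $\delta_y\le1$, we have
\begin{align}\label{Remove}
\delta_y^2\ge1/\theta,\qquad\psi(y)\le\theta-1,\quad y\in Y.
\end{align}
Thus $\tr(S(LI-S)^{-1})=\sum_{y\in Y}\psi(y)\le(\theta-1)a$. The identity
$L(LI-S)^{-1}=I+S(LI-S)^{-1}$ and \eqref{Frame} now give
\begin{align}\label{Psi}
\int\psi\,d\rho\le\frac{a+\Lambda(\theta-1)a}L\le\frac a\theta .
\end{align}

For $x$ in the support of $\rho$ let $\delta(x)$ be the distance from $u(x)$ to
the span of all $u(y)$, $y\in Y$. If $x\notin Y$ and $\psi(x)<1$, then
$Y\cup\{x\}$ is a competitor, and so $\theta\delta(x)^2(1-\psi(x))\le1$. This
implies $\delta(x)^2\le1/\theta+\psi(x)$, an inequality that is trivial for the
remaining $x$. By \eqref{Frame} and \eqref{Psi},
\begin{align*}
a-|Y|=\int\delta(x)^2d\rho(x)\le\frac{2a}\theta=\eta a .
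\end{align*}

It remains to construct $f_y$. Let $\ell_y\in\cQ_k$ be the component of $u(y)$
orthogonal to the other $u(y')$, normalized by $\ell_y(y)=1$. It vanishes on
$Y\setminus\{y\}$ and satisfies $G(\ell_y)=1/(\delta_y^2B_G(y))$. By
\eqref{Berg}, \eqref{Remove} and \eqref{Contact},
\begin{align*}
|\ell_y(x)|\le\Big(\frac{\theta B_G(x)}{B_G(y)}\Big)^{1/2}
\le\theta^{1/2}\frac{B_H(y)}{B_H(x)},\quad x\in E.
\end{align*}
Put $f_y=\ell_y\cdot(R^H_y/B_H(y))^2$. Then $f_y(y')=\delta_{yy'}$ and
$|f_y(x)|\le\theta^{1/2}\kappa(x,y)$. Since
$\sum_{y\in Y}\kappa(x,y)=\ip{Sv(x)}{v(x)}<L$, we obtain \eqref{IntH}.
\end{proof}

\begin{corollary}\label{IntCor}
For every nonempty compact $K\subset\C^N$, $n\in\N$ and $0<\eps<1$ there are
$Y\subset K$ and $f_y\in\cP_n(K)$ satisfying \eqref{Int}.
\end{corollary}
\begin{proof}
Take $E=\{1\}\times K$, $\eta=\eps/(N+1)$, $m=\lfloor\eta n/4\rfloor$ and
$k=n-2m$. Then $k\ge2m$. By \eqref{Dim}, $h_k\ge(1-\eta)^Nh_n$ and
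$d_k/d_m<(5/\eta)^N$. Theorem \ref{IntThm} with $\Lambda=(5/\eta)^N$ gives
\begin{align*}
|Y|\ge(1-\eta)^{N+1}h_n\ge(1-\eps)h_n,
\end{align*}
and the right-hand side of \eqref{IntH} is at most $(5/\eta)^{N+3}$.
\end{proof}

Let $f$ be continuous on $K$ and let $P\in\cP_n(K)$ be a best uniform
approximation to it. Then $P+\sum_{y\in Y}(f(y)-P(y))f_y$ interpolates $f$ on $Y$,
and its error is at most $1+C$ times that of $P$, where $C$ is the constant in
\eqref{Int}. For $K\subset\R^N$ these interpolants converge uniformly to $f$ as
$n\to\infty$. This extends Bernstein's theorem on interpolation with excess
degree from an interval to every compact subset of $\R^N$.

\section{Open problems}

\textit{Problem 1.} Determine how the best constants in \eqref{Main} and
\eqref{Int} grow as $\eps\to0$. For $N=1$ Corollary \ref{MeshCor} gives
$O(1/\eps)$, while on a circle de la Vall\'ee Poussin means give
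$O(\log(1/\eps))$. Does the logarithmic bound hold for all compact subsets of
$\C$?

\textit{Problem 2.} The sets in Corollaries \ref{MeshCor} and \ref{IntCor} come
from different extremal problems. In the settings of \cite{MO10,LO16} the Fekete
points serve both purposes. Does every compact $K\subset\C^N$ contain a single
set that is a mesh of degree $\lfloor(1-\eps)n\rfloor$ and admits bounded
interpolation in degree $\lceil(1+\eps)n\rceil$, with constants depending only on
$N$ and $\eps$?

\textit{Problem 3.} The proof of Theorem \ref{MeshThm} recovers $P(x)$ from the
values of $P$ on $X$ by a linear formula, but its coefficients are rational
rather than polynomial in $x$. For compact $K\subset\R^N$, are there linear
operators from the continuous functions on $K$ to $\cP_{2n}(K)$ that reproduce
$\cP_n(K)$ and have norms bounded in terms of $N$ alone?

\end{document}
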